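\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[title]{appendix}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\A}{\mathcal A^\gamma_\sigma}
\newcommand{\bs}{\mathbf s}

\title{The limits of rapid boundary stabilization under time-varying uncertainty: the optimal decay rate and the Gevrey-2 threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the equation $y_t=\Delta y+a(t,x)y$ can be stabilized from the boundary, in any dimension, by a controller that does not know the future of $a$. Let the potentials have size $\sigma$ and Gevrey order $\gamma$ in time. If $\gamma<2$, such a controller can reach zero in any time. If $\gamma>2$, the best decay rate over all such controllers, linear or not, lies between $c\ln^2(2+1/\sigma)-\sigma$ and $C\ln^2(2+1/\sigma)-\sigma$. Thus arbitrarily small smooth uncertainties rule out rapid and finite-time stabilization, and large ones rule out stabilization altogether. The largest uncertainty compatible with a large rate $\lambda$ is exponentially small in $\sqrt\lambda$, and this limitation persists for the local stabilization of the Allen--Cahn equation. The proof constructs random potentials whose adjoint equation has compactly supported martingale solutions.
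\end{abstract}

{\bf Keywords.} Quantitative stabilization, robustness, causality, Gevrey class, controllability
\vskip 5pt
{\bf AMS subject classifications.} 35K10, 93B05, 93D15, 93D21

\section{Introduction}
\subsection{Motivation}
\noindent\textit{Quantitative rapid stabilization and robustness.} Feedback can make a parabolic equation decay at any rate $\lambda$, at the price of a large constant in the estimate
\[
\|y(t)\|\le M_\lambda e^{-\lambda t}\|y_0\|.
\]
Backstepping \cite{CN}, the frequency Lyapunov method \cite{X} and linear--quadratic theory \cite{XXZ2} give $M_\lambda=e^{C\sqrt\lambda}$ for boundary or internal controls. Recently, Xiang, Xiao and Zhang \cite{XXZ} obtained $M_\lambda=e^{C\sqrt\lambda\ln\lambda}$ by modal decomposition, for the local boundary stabilization of the one-dimensional Allen--Cahn equation.

The first reason given in \cite{XXZ} for estimating $M_\lambda$ is robustness. A perturbation of size $\sigma$ may lower the rate to $\lambda-C\sigma M_\lambda$, so the guaranteed margin is tiny. This is only a sufficient condition for particular linear laws. It does not say whether a nonlinear or adaptive controller could tolerate much more.

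The same question arises for semilinear equations. The boundary designs of Karafyllis--Krsti\'c \cite{KK} and Katz--Fridman \cite{KF} are global when the growth bound of the nonlinear term lies below a threshold. Arbitrary bounds can be handled by spreading more and more actuators over the domain \cite{AT,KR}. One would like to know whether the threshold for boundary control comes from the methods or from the equation.\\[-2mm]

\noindent\textit{Time-varying potentials and causality.} The heat equation with any bounded potential $a(t,x)$ is null controllable in any time \cite{FI,FZ}. However, the control at time $t$ depends on the values of $a$ after $t$. So do the Riccati feedback laws for nonautonomous equations; see \cite{BRS} and the comments in \cite{XXZ2}.

In one dimension, backstepping avoids this, since its kernel at time $t$ is built from the time derivatives of $a$ at $t$. It requires $a$ to be analytic, or Gevrey of order at most two, in time \cite{Col,MK}. Kannai \cite{Kan} showed that the kernel may fail to exist for smooth coefficients, but this does not exclude other designs.

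We show that both restrictions belong to the equation: no controller can remove the threshold on the size, or go beyond Gevrey order two.\\[-2mm]

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a smooth bounded domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. We consider
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
y_t=\Delta y+a(t,x)y&\text{in }(0,+\infty)\times\Omega,\\[1mm]
y=u\mathbf 1_\Gamma&\text{on }(0,+\infty)\times\partial\Omega,\\[1mm]
y(0)=y_0\in L^2(\Omega).
\end{array}\right.
\end{equation}
For bounded $a$ and $u\in L^\infty_{\rm loc}([0,+\infty);L^2(\Gamma))$, it has a unique solution by transposition, and $y\in C([0,+\infty);L^2(\Omega))$. For $\sigma>0$ and $1\le\gamma<\infty$, set
\[
\A=\bigl\{a\in C^\infty([0,+\infty);C(\overline\Omega)):\ |\partial_t^pa|\le\sigma\,p!^{\gamma}\ \text{ for all }p\ge0\bigr\}.
\]
Let $\mathcal A^\infty_\sigma$ consist of all continuous $a$ with $|a|\le\sigma$. These sets carry the topology of locally uniform convergence.

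\begin{definition}\label{def}
A \textit{causal controller} for $\A$ assigns a control $u$ to each pair $(y_0,a)\in L^2(\Omega)\times\A$ so that, for each fixed $y_0$:
\begin{itemize}
\item[(a)] potentials that agree on $[0,t]$ receive controls that agree on $(0,t)$;
\item[(b)] for every $T>0$, the map $a\mapsto y\in C([0,T];L^2(\Omega))$ is Borel and bounded.
\end{itemize}
It \textit{achieves the rate} $\lambda\in\mathbb R$ if there is $M$ such that $\|y(t)\|\le Me^{-\lambda t}\|y_0\|$ for all $t\ge0$, all $y_0$ and all $a\in\A$. We denote by $\Lambda_\gamma(\sigma)$ the supremum of the rates achieved by causal controllers.
\end{definition}

The definition covers static, dynamic, sampled, observer-based and adaptive feedback laws, whenever the closed loop is well posed in the sense of (b). The controller may even use the whole past of the state and of the potential. No bound is imposed on its gains.

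\subsection{Main result}
\begin{theorem}[Optimal causal decay rate]\label{main}\hfill

\noindent\textup{(i)} Let $1\le\gamma<2$ and $\sigma>0$. There is $C>0$ such that, for every $T\in(0,1]$, some causal controller gives, for all $y_0$ and all $a\in\A$,
\[
y(t)=0\ \text{ for }t\ge T,\qquad \|u(t)\|_{L^2(\Gamma)}+\|y(t)\|\le e^{C/T}\|y_0\|\ \text{ for }t\ge0.
\]
In particular, $\Lambda_\gamma(\sigma)=+\infty$, and each rate $\lambda\ge1$ is achieved with $M=e^{(C+1)\sqrt\lambda}$.

\smallskip
\noindent\textup{(ii)} Let $2<\gamma\le\infty$. There are $c_*,C_*>0$, depending only on $\Omega,\Gamma,\gamma$, such that for every $\sigma>0$,
\begin{equation}\label{rate}
c_*\ln^2\Bigl(2+\frac1\sigma\Bigr)-\sigma\ \le\ \Lambda_\gamma(\sigma)\ \le\ \lambda_\sigma:=C_*\ln^2\Bigl(2+\frac1\sigma\Bigr)-\sigma .
\end{equation}
The lower bound is achieved by a linear sampled-data feedback that does not use $a$. The upper bound holds in the following stronger form. There is a nonzero, nonnegative $\zeta_0\in L^2(\Omega)$ such that, for every causal controller and every $y_0$, some $a\in\A$ gives
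\begin{equation}\label{path}
\|y(j)\|\ge e^{-\lambda_\sigma j}\,|\langle y_0,\zeta_0\rangle|,\qquad\forall j\in\mathbb N.
\end{equation}
\end{theorem}

We know of no earlier finite upper bound on the decay rate in this setting. Its proof has two ingredients.
\begin{itemize}
\item[1.] A compactly supported solution of the adjoint equation would give a quantity that no boundary control can affect. Unique continuation forbids such solutions. We show that they exist once they are allowed to jump in time by increments with independent random signs. A causal controller cannot anticipate these signs, so the quantity is conserved on average.
\item[2.] The adjoint solution jumps, but the potential remains smooth and gives no warning of the next sign. This is arranged by a gluing whose cost is affordable for every $\gamma>2$.
\end{itemize}

\begin{remark}
We add some comments on scope and on earlier ideas.
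\begin{itemize}
\item[1.] The upper bound uses the equation only on one cube inside $\Omega$. It therefore holds for any boundary actuation, including control of the whole boundary, and for internal controls whose support misses a ball. The potentials in \eqref{path} are Gevrey functions of $x$ as well.
\item[2.] Part (i) and the lower bound in (ii) are short consequences of the known cost of null controls. The former uses a time iteration as in \cite{LR,CN}, and the latter is the perturbation argument indicated in \cite{XXZ}.
\item[3.] Gluing exact solutions in regions where one of them dominates is the classical way to build counterexamples to unique continuation \cite{Pl,Mes}. Duality with martingale solutions is standard in stochastic control \cite{BRT,TZ}. Asking how much uncertainty any feedback can handle goes back to Xie--Guo \cite{XG}, for discrete-time systems.
\item[4.] We do not identify the best constants in \eqref{rate}, and the borderline case $\gamma=2$ is settled only in part; see Remark \ref{border}.
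\end{itemize}
\end{remark}

The questions of the previous subsection now have the following answers.

\begin{corollary}[Limits of robust stabilization]\label{cor1}
Let $2<\gamma\le\infty$.

\smallskip
\noindent\textup{(i) Critical size.} There is $\sigma_*\in(0,+\infty)$ such that some causal controller achieves a positive rate if $\sigma<\sigma_*$, and none does if $\sigma>\sigma_*$. For large $\sigma$, every causal controller has an exponentially growing solution.

\smallskip
\noindent\textup{(ii) No finite-time stabilization.} For no $\sigma>0$ and $T>0$ is there a causal controller with $y(T)=0$ for all $y_0$ and all $a\in\A$.

\smallskip
\noindent\textup{(iii) Optimal margin.} There are $c,C>0$ such that every large rate $\lambda$ can be achieved if $\sigma\le e^{-C\sqrt\lambda}$, and cannot be achieved if $\sigma\ge e^{-c\sqrt\lambda}$.
\end{corollary}

\begin{corollary}[The Allen--Cahn equation]\label{cor2}
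Let $2<\gamma\le\infty$ and $\sigma>0$, and replace the equation in \eqref{sys} by
\begin{equation}\label{AC}
y_t=\Delta y+y-y^3+a(t,x)y .
\end{equation}
Suppose that, for some $\lambda,\rho,M>0$, a causal controller defined for $\|y_0\|\le\rho$ gives $\|y(t)\|\le Me^{-\lambda t}\|y_0\|$ for all $t\ge0$ and $a\in\A$. Then $\lambda\le\lambda_\sigma$.
\end{corollary}

Here a solution of \eqref{AC} is any $y\in C([0,+\infty);L^2(\Omega))$ that is a weak solution of class $L^2_tH^1_x\cap L^4_{t,x}$ on compact subsets of $[0,+\infty)\times\Omega$.\\[-2mm]

\noindent\textbf{Organization of the paper.} Section \ref{design} constructs the controllers. Section \ref{construction}, the main part of the work, constructs the potentials and their adjoint solutions on an interval. Section \ref{upper} derives the upper bound. The appendices contain the gluing lemma and the proofs of the corollaries.\\[-2mm]

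\noindent\textbf{Notation.} We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Omega)$. We set $\kk=1+|k|$ for $k\in\mathbb Z$, and $L=\partial_t+\partial_x^2$. The letters $c,C$ denote positive constants that may change from line to line, and $F_1\asymp F_2$ means $cF_2\le F_1\le CF_2$.

\section{Control design}\label{design}
We use the following result of Fern\'andez-Cara and Zuazua \cite{FZ}, in its dual form. Let $\mathcal O$ be a smooth bounded domain and $\omega\subset\mathcal O$ a nonempty open set. For every bounded potential $b$, the Dirichlet problem $z_t=\Delta z+bz+\mathbf 1_\omega v$ can be steered from any $z_0$ to zero in time $T$, with
\begin{equation}\label{cost}
\|v\|_{L^2((0,T)\times\omega)}\le \exp\Bigl(C(\mathcal O,\omega)\bigl(1+T^{-1}+T\|b\|_\infty+\|b\|_\infty^{2/3}\bigr)\Bigr)\|z_0\|_{L^2(\mathcal O)}.
\end{equation}

\begin{lemma}\label{step}
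For each $\bar\sigma>0$ there is $C_1\ge1$ with the following property. Let $s\ge0$ and $\tau\in(0,1]$, and let $\hat a$ be continuous on $[s,s+\tau]\times\overline\Omega$ with $|\hat a|\le\bar\sigma$. There is a control on $(s,s+\tau)$, linear in $y(s)$ and Borel in $(\hat a,y(s))$, such that for every $a$ with $|a|\le\bar\sigma$,
\[
\|u(t)\|_{L^2(\Gamma)}+\|y(t)\|\le e^{C_1/\tau}\|y(s)\|\ \text{ on }[s,s+\tau],\qquad
\|y(s+\tau)\|\le e^{C_1/\tau}\|a-\hat a\|_\infty\|y(s)\|.
\]
\end{lemma}
\begin{proof}
We first define the control and the solution $\hat y$ for the potential $\hat a$. Take $u=0$ up to time $s+\tau/2$. At that time, $\hat y$ has $H^1_0$ norm at most $C\tau^{-1/2}\|y(s)\|$.

Choose a smooth domain $\mathcal O\supset\Omega$ with $\partial\Omega\setminus\Gamma\subset\partial\mathcal O$, and a ball $\omega\subset\mathcal O\setminus\overline\Omega$. Extend $\hat y(s+\tau/2)$ and $\hat a$ by zero, and apply the null control of minimal norm on $(s+\tau/2,s+\tau)$. It is linear in the datum. It is also Borel in $(\hat a,y(s))$, being the limit of the minimizers of $\|v\|^2_{L^2}+m\|z(s+\tau)\|_{L^2}^2$ as $m\to\infty$. By \eqref{cost} and parabolic regularity, the controlled solution $z$ is bounded by $e^{C/\tau}\|y(s)\|$ in $C([s+\tau/2,s+\tau];H^1_0(\mathcal O))$. Set $u=z|_\Gamma$. Then $\hat y=z|_\Omega$ and $\hat y(s+\tau)=0$.

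Now apply the same $u$ with the potential $a$. The difference $y-\hat y$ has zero initial and boundary data, potential $a$, and source $(a-\hat a)\hat y$. The energy estimate gives both inequalities.
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}\,(i).} We may assume $1<\gamma<2$, and we take $\bar\sigma=2\sigma$. For $\tau\le1/e$, set $p=\lfloor(e\tau)^{-1/(\gamma-1)}\rfloor$. Let $\hat a$ be the Taylor polynomial of $a$ in $t$ at time $s$, of degree $p-1$. On $[s,s+\tau]$,
\[
|a-\hat a|\le\sigma\,p!^{\gamma-1}\tau^p\le\sigma e^{-p}.
\]
Since $1/(\gamma-1)>1$, there is $\tau_*\in(0,1/e]$ such that $\sigma e^{-p}\le e^{-5C_1/\tau}$ for $\tau\le\tau_*$.

Put $T'=\min\{T,\tau_*\}$, $t_j=(1-2^{-j})T'$ and $\tau_j=t_{j+1}-t_j$. Apply Lemma \ref{step} on each $[t_j,t_{j+1}]$ with this $\hat a$, and take $u=0$ after $T'$. The controller is causal, and
\[
\|y(t_{j+1})\|\le e^{-4C_1/\tau_j}\|y(t_j)\|=e^{-2C_1/\tau_{j+1}}\|y(t_j)\|.
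\]
Hence $\|u(t)\|_{L^2(\Gamma)}+\|y(t)\|$ is at most $e^{2C_1/T'}\|y_0\|$ on $[0,t_1]$, and at most $e^{-C_1/\tau_j}\|y_0\|$ on $[t_j,t_{j+1}]$ for $j\ge1$. In particular $y(T')=0$. The last assertion follows by taking $T=\lambda^{-1/2}$.\hfill$\square$\\[-2mm]

\noindent\textit{Proof of the lower bound in \eqref{rate}.} Take $\bar\sigma=1$ and $\hat a=0$. If $\sigma\le e^{-2C_1}$, apply Lemma \ref{step} on consecutive intervals of length $\tau=2C_1/\ln(1/\sigma)$. Each step multiplies the norm by at most $\sqrt\sigma$. Therefore
\[
\|y(t)\|\le\sigma^{-1}\exp\Bigl(-\frac{\ln^2(1/\sigma)}{4C_1}\,t\Bigr)\|y_0\|.
\]
If $\sigma>e^{-2C_1}$, the control $u=0$ achieves the rate $\lambda_1-\sigma$, where $\lambda_1>0$ is the first Dirichlet eigenvalue. Together these give the bound.\hfill$\square$

\begin{remark}\label{border}
The proof of (i) also works under the bounds $|\partial_t^pa|\le\sigma R^pp!^2$ when $5eC_1R<1$, with $p=\lfloor(eR\tau)^{-1}\rfloor$. We leave the case of large $R$ open. Note also that a controller with a preview of $a$, however short, can use Lemma \ref{step} with $\hat a=a$ and reach zero. The obstruction in (ii) is thus entirely due to causality.
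\end{remark}

\section{Construction of the potentials}\label{construction}
Throughout this section, $2<\gamma<3$ is fixed.

\subsection{Strategy of the construction}
We work on $(-1,1)$. The construction depends on a family of signs $\bs=(s_{k,i})_{k\in\mathbb Z,\,i\ge1}$ in $\{-1,1\}$. It also involves time steps $\delta_k$, which are powers of two. We call $i\delta_k$ the \textit{date} of the sign $s_{k,i}$.

\begin{proposition}\label{prop}
There are $\kappa_0,n_0\ge1$ such that the following holds for every integer $n\ge n_0$, with $\kappa=\kappa_0n^2$. There are steps $\delta_k$ and, for each $\bs$, real functions $a$ on $[0,+\infty)\times\mathbb R$ and $\zeta$ on $[0,+\infty)\times(-1,1)$ with these properties.
\begin{itemize}
\item[\textup{(P1)}] $a$ is smooth, vanishes for $|x|\ge1$, and satisfies $|\partial_t^p\partial_x^qa|\le e^{-n/2}(p!\,q!)^\gamma$ for all $p,q\ge0$.
\item[\textup{(P2)}] $a(t,\cdot)$ depends only on the signs dated before $t$, and $\zeta(t,\cdot)$ only on those dated at or before $t$. On compact subsets of $[0,+\infty)\times(-1,1)$, both depend on finitely many signs. Moreover, $\zeta(0,\cdot)>0$.
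\item[\textup{(P3)}] For each compact interval $K\subset(-1,1)$ there is a power of two $\delta$ as follows. On each set $[j\delta,(j+1)\delta)\times K$, the function $\zeta$ is smooth up to the boundary and
\[
L\zeta+a\zeta=0.
\]
Its jump at time $j\delta$ is, on $K$, a finite linear combination of signs dated $j\delta$, with coefficients independent of $\bs$.
\item[\textup{(P4)}] $|\zeta|+|\zeta_x|\le C_ne^{\kappa t}e^{-1/(1-|x|)}$, with $C_n$ independent of $\bs$.
\end{itemize}
\end{proposition}

We place points $x_k$ accumulating at $\pm1$, and attach to each an exact solution $Z_k$ of $LZ_k=0$. At every multiple of $\delta_k$, a fresh copy of a fixed profile is added to $Z_k$ with a new sign. The newest copy outweighs all older ones, so the size of $Z_k$ is known whatever the signs are.

Near $x_k$, the function $Z_k$ is much larger than $Z_{k-1}$ and $Z_{k+1}$. There we switch $Z_{k-1}$ off and $Z_{k+1}$ on. The resulting error is tiny compared with $Z_k$, and the quotient defines $a$.

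\subsection{Quantitative estimate of the solutions $Z_k$}
Set $\varepsilon=(\gamma-2)/6$, fix an integer $P\ge6/\varepsilon$, and define
\[
x_k=\frac k{\kk},\quad h_k=\kk^{-2},\quad N_k=n\kk^P,\quad \Phi(x)=-(1-x^2)^{-P-2},\quad E_k=e^{n\Phi(x_k)}.
\]
One checks directly that
\begin{equation}\label{geom}
\frac{h_k}2\le|x_{k\pm1}-x_k|\le2h_k,\qquad \frac{\kk}2\le\frac1{1-x_k^2}\le\kk,\qquad \frac12\le\frac{\langle k\pm1\rangle}{\kk}\le2 .
\end{equation}
We will choose, in this order, a large integer $A$, the constant $\kappa_0$, a small $\eta>0$, and $n_0$. In this subsection, $c$ and $C$ do not depend on $\eta$, $n$, $k$ or $\bs$.

Put $m_k=AN_k$ and $\rho_k=8h_k$. The profile attached to $x_k$ is
\[
\phi_k(x)=E_k\,e^{b_k(x-x_k)}\Bigl(1+\frac{x-x_k}{\rho_k}\Bigr)^{m_k},\qquad b_k=n\Phi'(x_k)-\frac{m_k}{\rho_k}.
\]
It is positive for real $x$ with $|x-x_k|\le4h_k$, and $\phi_k(x_k)=E_k$.

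\begin{lemma}\label{dom}
If $A$ is large enough, then $\phi_{k\pm1}(x_k)\le e^{-N_k}E_k$ for all $k$ and $n$.
\end{lemma}
\begin{proof}
Let $j=k\pm1$ and $w=(x_k-x_j)/\rho_j$, so that $1/16\le|w|\le1/4$. Then
\[
\ln\phi_j(x_k)=n\Phi(x_j)+n\Phi'(x_j)(x_k-x_j)+m_j\bigl(\ln(1+w)-w\bigr).
\]
Between $x_j$ and $x_k$ we have $|\Phi''|\le C\langle j\rangle^{P+4}$. Hence the first two terms add up to at most $n\Phi(x_k)+C_0N_j$, with $C_0=C_0(P)$. The last term is at most $-m_jw^2/4\le-AN_j/1024$. As $N_k\le2^PN_j$, it suffices to take $A\ge1024(C_0+2^P)$.
\end{proof}

Fix such an $A$, and set
\[
\beta_k=\frac{2m_k}{\rho_k},\qquad \nu_k=2|b_k|\beta_k+\beta_k^2,\qquad \mu_k=b_k^2+\kappa .
\]
We have $\beta_k\asymp N_k\kk^2$, whereas $n|\Phi'(x_k)|\asymp N_k\kk^3$ for $k\ne0$. The numbers $b_k/n$ and $\beta_k/n$ do not depend on $n$. Thus $\nu_k\le b_k^2/100$ outside a finite set of indices that is independent of $n$. We choose $\kappa_0\ge1$ so that $\nu_k\le\kappa/100$ on this set. Then, for all $k$,
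\begin{equation}\label{mu}
\nu_k\le\frac{\mu_k}{100},\qquad \mu_k\asymp N_k^2\kk^6,\qquad \Bigl|\frac{\phi_k'}{\phi_k}\Bigr|\le|b_k|+\beta_k\le CN_k\kk^3,
\end{equation}
where the last bound holds on the complex disc $|x-x_k|\le4h_k$.

Let $g_k(\tau,x)$ be the solution of $\partial_\tau g_k+\partial_x^2g_k=0$ with $g_k(0,\cdot)=\phi_k$, given explicitly by
\[
g_k(\tau,x)=E_k\rho_k^{-m_k}e^{b_k(x-x_k)-b_k^2\tau}H_{m_k}(\tau,X-2b_k\tau),\qquad X=\rho_k+x-x_k,
\]
where $H_j(\tau,Y)=e^{-\tau\partial_Y^2}Y^j$ is a polynomial. The function $g_k$ is entire.

\begin{lemma}\label{copy}
For complex $\tau$ and $|x-x_k|\le4h_k$, write $g_k(\tau,x)=e^{-b_k^2\tau}\phi_k(x)q_k(\tau,x)$. Then
\[
|q_k|\le e^{\nu_k|\tau|},\qquad\text{and}\qquad |q_k|\ge e^{-6\nu_k|\tau|}\ \text{ if }\ \nu_k|\tau|\le m_k/64 .
\]
\end{lemma}
\begin{proof}
We drop the index $k$. We have $|X|\ge\rho/2=m/\beta$ and
\[
q=X^{-m}H_m(\tau,X-2b\tau)=X^{-m}e^{-\tau(2b\partial_X+\partial_X^2)}X^m.
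\]
Since $|\partial_X^jX^m|\le\beta^j|X|^m$, expanding the exponential gives the upper bound.

For the lower bound, let $z=\nu|\tau|/m\le1/64$ and $Y=X-2b\tau$. Then $|2b\tau|\le z|X|$ and $m|\tau|\le z|X|^2$. The recurrence $H_{j+1}=YH_j-2j\tau H_{j-1}$ shows that the ratios $R_j=H_j/H_{j-1}$ satisfy
\[
R_1=Y,\qquad R_{j+1}=Y-2j\tau/R_j.
\]
By induction, $|R_j-X|\le5z|X|$ for $1\le j\le m$. Indeed, this bound implies $|R_j|\ge|X|/2$, and hence $|R_{j+1}-X|\le z|X|+4z|X|$. Therefore $|q|\ge(1-5z)^m\ge e^{-6zm}$.
\end{proof}

Let $\delta_k$ be the power of two for which $\eta\le\delta_kN_k\kk^6<2\eta$. By \eqref{mu}, $\mu_k\delta_k\asymp\eta N_k$. Taking $\eta$ small and then $n_0$ large, we ensure that
\[
2\nu_k\delta_k\le m_k/64\qquad\text{and}\qquad\mu_k\delta_k\ge2 .
\]
With the convention $s_{k,0}=1$, define
\begin{equation}\label{Z}
Z_k(t,x)=\sum_{0\le i\le t/\delta_k}s_{k,i}\,e^{\kappa i\delta_k}g_k(t-i\delta_k,x).
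\end{equation}
On each interval $[t^*,t^*+\delta_k)$ with $t^*=I\delta_k$, $I\in\mathbb N$, this function is the restriction of an entire solution of $LZ=0$. When working on such an interval, we also write $Z_k$ for that entire solution.

\begin{lemma}\label{size}
For complex $t,x$ with $|t-t^*|\le2\delta_k$ and $|x-x_k|\le4h_k$,
\[
e^{-3\mu_k\delta_k}\le\frac{|Z_k(t,x)|}{e^{\kappa t^*}|\phi_k(x)|}\le e^{3\mu_k\delta_k}.
\]
\end{lemma}
\begin{proof}
Drop the index $k$, and put $\tau=t-t^*$. Then
\[
Z=e^{\kappa t^*}\phi(x)\,e^{-b^2\tau}\sum_{i=0}^Is_{I-i}\,e^{-i\mu\delta}q(\tau+i\delta,x).
\]
By Lemma \ref{copy}, the term $i=0$ has modulus between $e^{-0.12\mu\delta}$ and $e^{0.02\mu\delta}$. The term of index $i\ge1$ has modulus at most $e^{-i\mu\delta+(i+2)\nu\delta}\le e^{-0.97i\mu\delta}$. Since $\mu\delta\ge2$, these terms add up to less than $\frac12e^{-0.12\mu\delta}$. The result follows from $|b^2\tau|\le2\mu\delta$.
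\end{proof}

We now compare neighbors. Set
\[
\ell_k=\eta\kk^{-3},\qquad J_k=[x_k-\ell_k,x_k+\ell_k],\qquad \delta_k'=\min\{\delta_{k-1},\delta_k,\delta_{k+1}\}.
\]
For $\eta\le1/16$, \eqref{geom} shows that the intervals $J_k$ are disjoint. It also shows that the disc $|x-x_k|\le2\ell_k$ lies in the disc $|x-x_j|\le4h_j$ for $j=k-1,k,k+1$.

A \textit{cell} is a rectangle $R=[t_0,t_0+\delta_k']\times J_k$ with $t_0\in\delta_k'\mathbb N$. Since the steps are powers of two, none of $Z_{k-1},Z_k,Z_{k+1}$ jumps inside a cell. Let
\[
R^*=\bigl\{(t,x)\in\mathbb C^2:\ \operatorname{dist}(t,[t_0,t_0+\delta_k'])\le\delta'_k,\ |x-x_k|\le2\ell_k\bigr\},\qquad E=E_ke^{\kappa t_0}.
\]
For $j=k-1,k,k+1$, we have $\kappa\delta_j\le\mu_j\delta_j\le C\eta N_k$. By \eqref{mu}, $\ln|\phi_j|$ varies by at most $C\eta N_k$ on the disc $|x-x_k|\le2\ell_k$. We fix $\eta$ so small that Lemmas \ref{dom} and \ref{size} yield
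\begin{equation}\label{key}
e^{-N_k/10}\le\frac{|Z_k|}E\le e^{N_k/10},\qquad \frac{|Z_{k\pm1}|}E\le e^{-9N_k/10}\qquad\text{on }R^*.
\end{equation}

\subsection{Quantitative estimate of the potential}
For a smooth function on a rectangle, set
\[
[v]=\sup_{p,q\ge0}\frac{\|\partial_t^p\partial_x^qv\|_\infty}{(p!\,q!)^\gamma}.
\]
Leibniz's rule and $\sum_i\binom pi^{-1}\le3$ give $[vw]\le9[v][w]$.

Fix $\chi_0:\mathbb R\to[0,1]$ of Gevrey order $1+\varepsilon$, equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,+\infty)$. The next lemma, proved in Appendix \ref{appA}, cuts off a solution with an error that is flat at both ends of a time interval.

\begin{lemma}[Gluing]\label{glue}
Let $0<\delta,\ell\le1$, and put
\[
R=[0,\delta]\times[-\ell,\ell],\qquad R^*=\{(t,x)\in\mathbb C^2:\ \operatorname{dist}(t,[0,\delta])\le\delta,\ |x|\le2\ell\},
\]
\[
\chi(x)=\chi_0(x/\ell),\qquad \mathcal E=\exp\bigl(C(\ell^{-2/\varepsilon}+\delta^{-1/(1+\varepsilon)})\bigr),
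\]
with a suitable $C=C(\gamma)$. If $W$ is holomorphic near $R^*$ and $|W|\le1$ on $R^*$, then $[W]\le\mathcal E$ on $R$. If moreover $W$ is real on $R$ and $LW=0$, there is a real smooth function $\widetilde W$ on $R$, depending linearly on $W$, such that:
\begin{itemize}
\item[\textup{(a)}] $\widetilde W=\chi W$ when $t\in\{0,\delta\}$, and when $|x|\ge\ell/2$;
\item[\textup{(b)}] $L\widetilde W$ vanishes to infinite order at $t=0$ and at $t=\delta$;
\item[\textup{(c)}] $[\widetilde W]+[L\widetilde W]\le\mathcal E$.
\end{itemize}
\end{lemma}

\noindent\textit{Proof of Proposition \ref{prop}.} Between $J_k$ and $J_{k+1}$, set $\zeta=Z_k+Z_{k+1}$ and $a=0$. On a cell $R=[t_0,t_0+\delta_k']\times J_k$, apply Lemma \ref{glue}, after translation and normalization, to $W=Z_{k+1}-Z_{k-1}$. For $t_0\le t<t_0+\delta_k'$, set
\[
\zeta=Z_k+Z_{k-1}+\widetilde W,\qquad a=-\frac{L\widetilde W}{\zeta}.
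\]
By (a), $\zeta$ equals $Z_{k-1}+Z_k$ near the left end of $J_k$, and $Z_k+Z_{k+1}$ near the right end. So the pieces agree in $x$.

We estimate $a$. Since $P\ge6/\varepsilon$, we have $\kk^{6/\varepsilon}\le N_k/n$. With $\eta$ now fixed, this gives
\begin{equation}\label{small}
\ln\mathcal E\le C\Bigl(\kk^{6/\varepsilon}+(N_k\kk^6)^{1/(1+\varepsilon)}\Bigr)\le CN_k\,n^{-\varepsilon/(1+\varepsilon)} .
\end{equation}
Thus $\ln\mathcal E/N_k\to0$ as $n\to\infty$, uniformly in $k$. This is the step that needs $\gamma>2$. By \eqref{key} and Lemma \ref{glue},
\[
[E/Z_k]\le e^{N_k/10}\mathcal E,\qquad [(Z_{k-1}+\widetilde W)/E]+[L\widetilde W/E]\le3e^{-9N_k/10}\mathcal E .
\]
Let $v=(Z_{k-1}+\widetilde W)/Z_k$, so that $\zeta=Z_k(1+v)$. For $n_0$ large, we obtain
\[
[v]+[L\widetilde W/Z_k]\le e^{-7N_k/10}.
\]
Hence $\zeta$ does not vanish on $R$, and the Neumann series gives $[1/(1+v)]\le2$. Consequently,
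\[
[a]\le18e^{-7N_k/10}\le e^{-N_k/2}\qquad\text{on }R.
\]
By (a) and (b), $a$ vanishes to infinite order on $\partial R$. The pieces therefore form a smooth function. Since $N_k\to\infty$, its extension by zero to $|x|\ge1$ is smooth too. This proves (P1).

On the cell, $a$ and $\zeta$ depend only on the signs $s_{j,i}$ with $|j-k|\le1$ dated at or before $t_0$. Also $a(t_0,\cdot)=0$ on $J_k$. By (a), at a time in $\delta_k'\mathbb N$ the one-sided limits of $\zeta$ on $J_k$ are those of
\[
Z_k+(1-\chi)Z_{k-1}+\chi Z_{k+1}.
\]
By \eqref{Z}, $Z_j(0,\cdot)=\phi_j>0$, and $Z_j$ jumps by $s_{j,i}e^{\kappa i\delta_j}\phi_j$ at time $i\delta_j$. Together with $L\zeta+a\zeta=0$, which holds by construction, this gives (P2) and (P3).

Finally, \eqref{geom} and \eqref{mu} give
\[
E_k\le\exp(-cN_k\kk^2),\qquad |\phi_k|\le E_k\exp(CN_k\kk)\ \text{ for }|x-x_k|\le4h_k.
\]
Use Lemma \ref{size} and Cauchy's estimate outside the cells, and \eqref{key}, \eqref{small} and Lemma \ref{glue} on them. We find
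\[
|\zeta|+|\zeta_x|\le Ce^{\kappa t}\exp\bigl(-cN_k\kk^2+CN_k\kk\bigr)\qquad\text{on }[x_k,x_{k+1}].
\]
On this interval $1/(1-|x|)\le\kk+1$, and (P4) follows.\hfill$\square$

\section{Proof of the upper bound; Theorem \ref{main}}\label{upper}
It remains to prove \eqref{path}, which implies $\Lambda_\gamma(\sigma)\le\lambda_\sigma$. We proceed in three steps.\\[-1mm]

\noindent\textbf{Step 1. We pass from the interval to a cube.}\\[-2mm]

After a translation, $\Omega$ contains the closure of a cube $Q=(-r,r)^d$. Apply Proposition \ref{prop} with a Gevrey order $\gamma_0$ satisfying $2<\gamma_0<\min\{\gamma,3\}$. Let now $\bs=(\bs^1,\dots,\bs^d)$ consist of $d$ families of signs, with all dates multiplied by $r^2$. Define
\[
a^\bs(t,x)=\frac1{r^2}\sum_{l=1}^da\Bigl(\frac t{r^2},\frac{x_l}r;\bs^l\Bigr),\qquad
\zeta^\bs(t,x)=c_n\prod_{l=1}^d\zeta\Bigl(\frac t{r^2},\frac{x_l}r;\bs^l\Bigr),
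\]
where $x_l$ denotes the $l$-th coordinate and $\zeta^\bs$ is extended by zero outside $Q$. Between jumps, $\partial_t\zeta^\bs+\Delta\zeta^\bs+a^\bs\zeta^\bs=0$ in $Q$. By (P4), we can choose $c_n>0$ so that
\[
\|\zeta^\bs(t)\|\le e^{\kappa't},\qquad\kappa':=d\kappa_0n^2/r^2.
\]
The function $\zeta_0:=\zeta^\bs(0)$ is independent of $\bs$ and positive in $Q$. By (P1), (P2) and (P4), the maps $\bs\mapsto a^\bs$ and $\bs\mapsto\zeta^\bs(t)\in L^2(\Omega)$ are continuous for the product topology.

Since $\gamma_0<\gamma$, (P1) gives $a^\bs\in\mathcal A^\gamma_{\sigma'}$ with $\sigma'=C_2e^{-n/2}$, for some $C_2=C_2(r,d,\gamma)$. Given $\sigma>0$, let $n\ge n_0$ be the smallest integer with $\sigma'\le\min\{\sigma,1\}$, and put $\alpha=\sigma-\min\{\sigma,1\}$. Then $n\le C\ln(2+1/\sigma)$. For a suitable $C_*$ independent of $\sigma$, we obtain
\begin{equation}\label{choice}
\alpha+a^\bs\in\A\quad\text{for all }\bs,\qquad \kappa'-\alpha\le\lambda_\sigma .
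\end{equation}

\noindent\textbf{Step 2. We find a quantity that is conserved on average.}\\[-2mm]

Give the signs the uniform product probability. Let $\mathbb E_s$ denote the average over the signs dated after $s$, with the other signs held fixed. We allow a source term, for later use.

\begin{lemma}\label{mart}
Let $b\in\mathbb R$. For each $\bs$, let $y^\bs$ solve
\[
y_t=\Delta y+(b+a^\bs)y+F^\bs\quad\text{in }\mathcal D'((0,+\infty)\times Q).
\]
Assume that $\bs\mapsto(y^\bs,F^\bs)\in C([0,T];L^2(Q))\times L^1((0,T)\times Q)$ is Borel and bounded for every $T$. Assume also that $y^\bs(t)$ depends only on the signs dated before $t$. Then $X(t)=e^{-bt}\int_Qy^\bs(t)\zeta^\bs(t)\,dx$ satisfies, for $0\le s\le t$ and every value of the fixed signs,
\[
\mathbb E_sX(t)=X(s)+\mathbb E_s\int_s^t\!\!\int_Qe^{-b\tau}F^\bs\zeta^\bs\,dx\,d\tau .
\]
\end{lemma}
\begin{proof}
For small $\varrho>0$, take $\xi\in C_c^\infty(Q;[0,1])$ equal to $1$ at distance at least $\varrho$ from $\partial Q$, with $|\nabla\xi|^2+|\Delta\xi|\le C\varrho^{-2}$. Let $X_\varrho(t)=e^{-bt}\int_Qy^\bs\xi\zeta^\bs\,dx$. By (P3), the jumps of $\xi\zeta^\bs$ in $(s,t]$ occur in a finite set of times that is independent of $\bs$. Between these times,
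\begin{equation}\label{drift}
X_\varrho'=e^{-bt}\int_Q\Bigl(F^\bs\xi\zeta^\bs+y^\bs\bigl(2\nabla\xi\cdot\nabla\zeta^\bs+\zeta^\bs\Delta\xi\bigr)\Bigr)dx .
\end{equation}

Let $t_*$ be one of these times. Neither $y^\bs(t_*)$ nor $\zeta^\bs(t_*-)$ depends on the signs dated $t_*$. By (P3), each factor of $\zeta^\bs$ jumps by a linear combination of such signs, and different factors use different signs. Hence the average of $\zeta^\bs(t_*)$ over these signs is $\zeta^\bs(t_*-)$. By Fubini's theorem,
\[
\mathbb E_s\bigl(X_\varrho(t_*)-X_\varrho(t_*-)\bigr)=0.
\]

Now integrate \eqref{drift} and apply $\mathbb E_s$. By (P4), the term in \eqref{drift} containing derivatives of $\xi$ is $O(\varrho^{-2}e^{-r/\varrho})$, uniformly in $\bs$ and on $[s,t]$. Letting $\varrho\to0$ proves the lemma.
\end{proof}

\noindent\textbf{Step 3. We choose the signs against a given controller.}\\[-2mm]

Fix a causal controller and a datum $y_0$. Let $y^\bs$ be the closed-loop solution for the potential $\alpha+a^\bs$, which is admissible by \eqref{choice}.

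Suppose two families have the same signs dated before $t$. By (P2), their potentials agree on $[0,t]$. By Definition \ref{def}\,(a), so do the controls, and hence the states. Together with Definition \ref{def}\,(b), this shows that Lemma \ref{mart} applies with $b=\alpha$ and $F^\bs=0$. Therefore
\[
X(0)=\langle y_0,\zeta_0\rangle,\qquad \mathbb E_jX(j+1)=X(j),\quad\forall j\in\mathbb N .
\]

Assume $X(0)\ge0$; otherwise replace $X$ by $-X$. The value $X(j)$ depends only on the signs dated in $(0,j]$. Once these are fixed, the identity above lets us choose the signs dated in $(j,j+1]$ so that $X(j+1)\ge X(j)$. By induction we obtain a single family $\bs$ for which, for every $j$,
\[
|\langle y_0,\zeta_0\rangle|\le X(j)\le e^{(\kappa'-\alpha)j}\|y^\bs(j)\|\le e^{\lambda_\sigma j}\|y^\bs(j)\| .
\]
This is \eqref{path}, and Theorem \ref{main} is proved.\hfill$\square$

\begin{remark}
Take $\gamma=\infty$ and $n=n_0$, so that $|a^\bs|\le dr^{-2}$. If $\sigma\ge dr^{-2}$, we may use $\alpha=\sigma-dr^{-2}$. The proof then shows that no rate above $C(d)r^{-2}-\sigma$ can be achieved as soon as one cube of side $2r$ inside $\Omega$ is free of actuators. To stabilize against all potentials of size $\sigma$, the actuators must therefore meet every such cube of side $C\sigma^{-1/2}$. This is the spacing used by distributed designs such as \cite{AT}.
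\end{remark}

\begin{appendices}
\section{Proof of the gluing lemma; Lemma \ref{glue}}\label{appA}
Recall that $\gamma=2+6\varepsilon$. Let $[\,\cdot\,]'$ be the norm $[\,\cdot\,]$ with $\gamma$ replaced by $2+5\varepsilon$. Then $[vw]'\le9[v]'[w]'$ and $[v]+[Lv]\le C[v]'$, so it suffices to estimate $[\,\cdot\,]'$. The constant in $\mathcal E$ may grow from line to line. We repeatedly use
\begin{equation}\label{elem}
B^p\le p!^{\,\vartheta}\exp(\vartheta B^{1/\vartheta}),\qquad B,\vartheta>0,\ p\in\mathbb N .
\end{equation}
Fix $\theta\in C_c^\infty((-1/2,1/2))$ of Gevrey order $1+\varepsilon$, equal to $1$ near $0$.\\[-2mm]

\noindent\textbf{Step 1. The elementary factors.} By Cauchy's estimate, $|\partial_t^p\partial_x^qW|\le p!\,q!\,\delta^{-p}\ell^{-q}$ on $R$. Moreover,
\[
|\partial_t^p\theta(t/\delta)|\le C(C/\delta)^pp!^{1+\varepsilon},\qquad |\partial_x^q\chi|\le(C/\ell)^qq!^{1+\varepsilon}.
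\]
Applying \eqref{elem} with $\vartheta=1+\varepsilon$, we get
\begin{equation}\label{fac}
[W]'+[\chi]'+[\theta(\cdot/\delta)]'\le\mathcal E .
\end{equation}
This proves the first assertion of the lemma.\\[-2mm]

\noindent\textbf{Step 2. A Borel construction.} Let $\gamma_1=2+3\varepsilon$ and $K=4e^{\gamma_1-1}$. For $p\ge1$, set
\[
w_p=Kp^{\gamma_1-1},\qquad B_p(t)=\frac{t^p}{p!}\,\theta(w_pt).
\]
Then $B_p^{(j)}(0)$ equals $1$ if $j=p$, and $0$ otherwise. On the support of $B_p$ we have $|t|\le1/w_p$. Leibniz's rule and $1/(p-i)!\le2^pi!/p!$ give
\[
|B_p^{(j)}|\le C^{j+1}j!^{1+\varepsilon}\,\frac{2^p}{p!}\,w_p^{j-p}.
\]
Now $p!^{\gamma_1-1}w_p^{-p}\le K^{-p}$ and $w_p^j\le K^j(j!\,e^p)^{\gamma_1-1}$. It follows that
\begin{equation}\label{borel}
\sum_{p\ge1}p!^{\gamma_1}\|B_p^{(j)}\|_\infty\le C^{j+1}j!^{\gamma_1+\varepsilon}\sum_{p\ge1}2^{-p}\le Cj!^{2+5\varepsilon}.
\end{equation}

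\noindent\textbf{Step 3. The correctors.} For $\tau\in\{0,\delta\}$ and $p\ge1$, define
\[
r_p^\tau=(-\partial_x^2)^p\bigl(\chi W(\tau,\cdot)\bigr)-\chi\,(-\partial_x^2)^pW(\tau,\cdot).
\]
These functions vanish for $|x|\ge\ell/2$. Use $(2p+q)!\le3^{2p+q}p!^2q!$, and then \eqref{elem} with $\vartheta=\varepsilon$. This gives
\begin{equation}\label{jets}
|\partial_x^qr^\tau_p|\le2(C/\ell)^{2p+q}(2p+q)!^{1+\varepsilon}\le\mathcal E\,p!^{\gamma_1}q!^{2}.
\end{equation}
Set
\[
\widetilde W(t,x)=\chi(x)W(t,x)+\sum_{\tau\in\{0,\delta\}}\theta\Bigl(\frac{t-\tau}\delta\Bigr)\sum_{p\ge1}r_p^\tau(x)B_p(t-\tau).
\]
By \eqref{fac}, \eqref{borel} and \eqref{jets}, the series converge with all their derivatives, and $[\widetilde W]'\le\mathcal E$. This proves (c). Property (a) is immediate.

Finally, $LW=0$ gives $\partial_t^pW=(-\partial_x^2)^pW$. Hence, for $\tau\in\{0,\delta\}$ and all $p\ge0$,
\[
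\partial_t^p\widetilde W(\tau,\cdot)=(-\partial_x^2)^p\bigl(\chi W(\tau,\cdot)\bigr).
\]
Therefore $\partial_t^pL\widetilde W(\tau,\cdot)=0$ for every $p$, which is (b).\hfill$\square$

\section{Proofs of Corollaries \ref{cor1} and \ref{cor2}}
\noindent\textit{Proof of Corollary \ref{cor1}.} The classes $\A$ increase with $\sigma$, so $\Lambda_\gamma$ is nonincreasing. By \eqref{rate}, it is positive for small $\sigma$ and negative for large $\sigma$. Take $\sigma_*=\sup\{\sigma:\Lambda_\gamma(\sigma)>0\}$. When $\lambda_\sigma<0$, \eqref{path} with $y_0=\zeta_0$ gives a growing solution. This proves (i).

A controller as in (ii) could be switched off at time $T$, and would then contradict \eqref{path} for $j\ge T$. Assertion (iii) follows by solving the two inequalities in \eqref{rate} for $\sigma$.\hfill$\square$\\[-2mm]

\noindent\textit{Proof of Corollary \ref{cor2}.} Suppose that $\lambda>\lambda_\sigma$. Take $y_0=\epsilon\zeta_0$ with $0<\epsilon\le\rho$, and recall that $\|\zeta_0\|\le1$. Let $y^\bs$ be the closed-loop solution of \eqref{AC} for the potential $\alpha+a^\bs$. Below, $C$ is independent of $\epsilon$, $j$ and $\bs$.

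Choose $\xi\in C_c^\infty(\Omega)$ equal to $1$ on $Q$. Multiplying \eqref{AC} by $\xi^2y$ gives
\[
\frac12\frac d{dt}\int_\Omega\xi^2y^2+\int_\Omega\xi^2y^4\le\int_\Omega\bigl(|\nabla\xi|^2+(1+\sigma)\xi^2\bigr)y^2 .
\]
With the assumed decay and the Cauchy--Schwarz inequality, we obtain
\[
\int_j^{j+1}\!\!\int_Q|y^\bs|^3\,dx\,dt\le C\epsilon^2e^{-2\lambda j},\qquad\forall j\in\mathbb N .
\]

Apply Lemma \ref{mart} with $b=1+\alpha$ and $F^\bs=-(y^\bs)^3$. By (P4) and \eqref{choice}, $e^{-bt}\|\zeta^\bs(t)\|_\infty\le Ce^{\lambda_\sigma t}$. Since $\lambda>\lambda_\sigma$, we have $\mathbb E_0X(t)\to0$ as $t\to\infty$. Since also $2\lambda>\lambda_\sigma$, the lemma yields
\[
\epsilon\|\zeta_0\|^2=X(0)\le C\epsilon^2\sum_{j\ge0}e^{(\lambda_\sigma-2\lambda)j}\le C\epsilon^2 .
\]
This is impossible for small $\epsilon$.\hfill$\square$
\end{appendices}

\begin{thebibliography}{99}\small
\bibitem{AT} A. Azouani and E. S. Titi, \emph{Feedback control of nonlinear dissipative systems by finite determining parameters -- a reaction-diffusion paradigm}, Evol. Equ. Control Theory, 3 (2014).
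\bibitem{BRT} V. Barbu, A. R\u a\c scanu and G. Tessitore, \emph{Carleman estimates and controllability of linear stochastic heat equations}, Appl. Math. Optim., 47 (2003).
\bibitem{BRS} V. Barbu, S. S. Rodrigues and A. Shirikyan, \emph{Internal exponential stabilization to a nonstationary solution for 3D Navier--Stokes equations}, SIAM J. Control Optim., 49 (2011).
\bibitem{Col} D. Colton, \emph{The solution of initial-boundary value problems for parabolic equations by the method of integral operators}, J. Differential Equations, 26 (1977).
\bibitem{CN} J.-M. Coron and H.-M. Nguyen, \emph{Null controllability and finite time stabilization for the heat equations with variable coefficients in space in one dimension via backstepping approach}, Arch. Ration. Mech. Anal., 225 (2017).
\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, \emph{The cost of approximate controllability for heat equations: the linear case}, Adv. Differential Equations, 5 (2000).
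\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{Kan} Y. Kannai, \emph{Nonexistence for a boundary value problem arising in parabolic theory}, Israel J. Math., 71 (1990).
\bibitem{KK} I. Karafyllis and M. Krsti\'c, \emph{Small-gain-based boundary feedback design for global exponential stabilization of one-dimensional semilinear parabolic PDEs}, SIAM J. Control Optim., 57 (2019).
\bibitem{KF} R. Katz and E. Fridman, \emph{Global stabilization of a 1D semilinear heat equation via modal decomposition and direct Lyapunov approach}, Automatica, 149 (2023).
\bibitem{KR} K. Kunisch and S. S. Rodrigues, \emph{Explicit exponential stabilization of nonautonomous linear parabolic-like systems by a finite number of internal actuators}, ESAIM Control Optim. Calc. Var., 25 (2019).
\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations, 20 (1995).
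\bibitem{Mes} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb., 72 (1992).
\bibitem{MK} T. Meurer and A. Kugi, \emph{Tracking control for boundary controlled parabolic PDEs with varying parameters: combining backstepping and differential flatness}, Automatica, 45 (2009).
\bibitem{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci., 11 (1963).
\bibitem{TZ} S. Tang and X. Zhang, \emph{Null controllability for forward and backward stochastic parabolic equations}, SIAM J. Control Optim., 48 (2009).
\bibitem{X} S. Xiang, \emph{Quantitative rapid and finite time stabilization of the heat equation}, ESAIM Control Optim. Calc. Var., 30 (2024).
\bibitem{XXZ} S. Xiang, Y. Xiao and C. Zhang, \emph{Quantitative rapid boundary stabilization via modal decomposition and its application to the Allen--Cahn equation}, arXiv:2607.03031 (2026).
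\bibitem{XXZ2} S. Xiang, Y. Xiao and C. Zhang, \emph{Quantitative rapid stabilization for parabolic equations via the linear quadratic theory}, arXiv:2606.09063 (2026).
\bibitem{XG} L.-L. Xie and L. Guo, \emph{How much uncertainty can be dealt with by feedback?}, IEEE Trans. Automat. Control, 45 (2000).
\end{thebibliography}
\end{document}
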